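\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbf{R}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\Hit}{\mathrm{Hit}}
\newcommand{\aaa}{\mathfrak{a}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\Rz}{\mathcal{R}}
\newcommand{\XX}{\mathsf{X}}
\newcommand{\cc}{\mathsf{c}}
\newcommand{\nn}{\mathsf{n}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\diag}{diag}

\title{Corners of limit cones of positive representations}
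\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the shape of the limit cone for positive representations, with no cusps, of closed surface groups and free groups into real split semisimple Lie groups. For every such representation, we prove that almost every supporting hyperplane touches the cone at a corner. In particular, the cone is the closed convex hull of countably many corners. For Hitchin representations into $\PSL_n\RR$ with $n\geq 4$, outside a meagre set of measure zero, every corner other than the principal ray is spanned by the Jordan projection of a closed curve.
\end{abstract}

\maketitle
\tableofcontents

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

\subsection{The limit cone}

Let $S$ be a compact connected orientable surface of negative Euler characteristic, possibly with boundary, and let $\Gamma=\pi_1(S)$. Let $G$ be a connected real split semisimple Lie group with trivial center, such as $\PSL_n\RR$ or $(\PSL_2\RR)^d$. We write $\aaa^+\subset\aaa$ for a closed Weyl chamber, $\alpha_1,\dots,\alpha_r$ for the simple roots, and $\lambda:G\to\aaa^+$ for the Jordan projection. For $\PSL_n\RR$, the vector $\lambda(g)$ lists the logarithms of the moduli of the eigenvalues of $g$. The \emph{limit cone} $\Lambda_\rho$ of a representation $\rho:\Gamma\to G$ is the smallest closed cone containing $\lambda(\rho(\Gamma))$.

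Benoist \cite{Ben} proved that limit cones of Zariski-dense groups are convex with nonempty interior. He also proved that, for infinitely generated groups, the only further constraint is symmetry under the opposition involution. Danciger, Gu\'eritaud and Kassel \cite{DGK} raised the problem of finding the shape of $\Lambda_\rho$ for the positive representations of higher Teichm\"uller theory, and of deciding which curves and currents reach its boundary. For $G=(\PSL_2\RR)^3$ they constructed examples where the projectivized cone is a polygon, and examples where it is strictly convex with a dense set of corners. Nolte \cite{Nol} independently constructed polyhedral examples for $(\PSL_2\RR)^d$. These computations concern specially chosen representations, for which the boundary is governed by simple curves.

The purpose of this paper is to prove a structure theorem valid for all positive representations with no cusps, and to identify the corners for generic Hitchin representations.

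\subsection{Main results}

We call $\rho$ \emph{positive with no cusps} if it is Borel Anosov \cite{Lab,GW} and its boundary map is positive in the sense of Fock--Goncharov \cite{FG}. This includes all Hitchin representations of closed surface groups, and the multi-Fuchsian representations with no cusps of \cite{DGK}.

Let $\ell=\sum_i\alpha_i$ and $K=\Lambda_\rho\cap\{\ell=1\}$. This is a compact convex subset of the open Weyl chamber. For $\varphi\in\aaa^*$ we set
\[
\beta(\varphi)=\min_K\varphi,\qquad \Omega_\varphi=\varphi-\beta(\varphi)\,\ell .
\]
The forms $\Omega_\varphi$ are the \emph{supporting forms} of $\Lambda_\rho$.

\begin{definition}
A point $v\in K$, or the ray through it, is a \emph{corner} if its normal cone $\{\varphi\in\aaa^* \mid \varphi(v)=\beta(\varphi)\}$ has nonempty interior. It is \emph{periodic} if it is proportional to $\lambda(\rho(\gamma))$ for some $\gamma\neq1$. It is \emph{principal} if $\alpha_1(v)=\dots=\alpha_r(v)$.
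\end{definition}

\begin{theorem}\label{thm:corners}
Let $\rho:\Gamma\to G$ be positive with no cusps. For Lebesgue almost every $\varphi\in\aaa^*$, the minimum of $\varphi$ on $K$ is attained at a single point, and this point is a corner.
\end{theorem}

In other words, all the curvature of $K$ sits at its corners, as it does for a polytope. No genericity is assumed on $\rho$.

\begin{corollary}\label{cor:shape}
The cone $\Lambda_\rho$ is the closed convex hull of its corners, which form a finite or countable set. Every extremal ray is a limit of corners. If $\rho$ is Zariski dense and $r\geq3$, then $\partial K$ is not $C^1$. If moreover $r=3$, the exterior angles of $K$ at its corners add up to $2\pi$.
\end{corollary}

The two regimes found in \cite{DGK} show that the number of corners can be finite or infinite.

Corners need not be periodic: for $G=(\PSL_2\RR)^2$, take two metrics on a Thurston stretch line along a lamination without closed leaves \cite{Thu}. Our second result says that such behavior is exceptional in the Hitchin component $\Hit_n(S)$ of $\PSL_n\RR$, whenever the rank is at least three.

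\begin{theorem}\label{thm:generic}
Let $S$ be closed and $n\geq4$. There is a subset of $\Hit_n(S)$, meagre and of Lebesgue measure zero, outside of which every nonprincipal corner of $\Lambda_\rho$ is periodic.
\end{theorem}

Thus, for generic $\rho$ and almost every $\varphi$, the infimum of $\varphi(\lambda(\rho(\gamma)))/\ell(\lambda(\rho(\gamma)))$ is attained by a closed curve $\gamma$, unless $\varphi$ is minimized on $K$ at the principal point.

\begin{remark}
Theorem~\ref{thm:generic} is incomplete in two respects. We do not rule out that the principal ray is a corner for a positive measure set of representations. We also do not prove generic periodicity for other groups, such as $\PSL_3\RR$ or $(\PSL_2\RR)^d$; the missing step is Proposition~\ref{prop:nondeg}. Neither restriction affects Theorem~\ref{thm:corners}.
\end{remark}

\begin{remark}
The closest precedents are due to Thurston and Bousch. Thurston \cite[\S10]{Thu} showed that for almost every deformation of a hyperbolic surface, the most stretched lamination is a simple closed curve. Bousch \cite{Bou} showed that almost every function $\cos(x-t)$ is maximized by a periodic orbit of the doubling map. In both cases the optimal measures are first confined to an explicit family, of laminations or of Sturmian measures. No such family is available in our setting.

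Hunt and Ott \cite{HO} conjectured that optimal orbits are periodic for almost every parameter in typical finite-dimensional families; see \cite{Boc}. For potentials ranging over an infinite-dimensional space, this type of statement was proved by Contreras \cite{Con} in the Baire sense, and by Gao--Shen--Zhang \cite{GSZ} and Hao--Koval--Li \cite{HKL} in the sense of prevalence. Those proofs use perturbations that are not available in a character variety.
\end{remark}

\subsection{Finding corners of the limit cone}

Both theorems rest on a criterion for a supporting hyperplane to touch at a corner. For a nonempty $J\subset\{1,\dots,r\}$, let $\aaa_J$ be the span of the coroots $\alpha_i^\vee$ with $i\in J$. Let $\varpi_J$ be the vector of $\aaa_J$ such that $\alpha_i(\varpi_J)=1$ for all $i\in J$.

\begin{definition}
Let $v\in K$, and let $J$ be the set of indices $i$ for which $\alpha_i(v)$ is smallest. A supporting form $\Omega$ vanishing at $v$ is \emph{regular} if there are $C,s>0$ such that:
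\begin{enumerate}
\item[(R1)] $|x-v|^2\leq C\,\Omega(x)$ for all $x\in K$;
\item[(R2)] $\Omega+s(\alpha_i-\alpha_j)\geq0$ on $K$ for all $i,j\in J$;
\item[(R3)] $\Omega(\varpi_J)\neq0$.
\end{enumerate}
\end{definition}

Away from the principal point, almost every supporting form is regular, for reasons of convexity alone (Lemma~\ref{lem:regular}).

\begin{theorem}\label{thm:criterion}
Let $\rho$ be positive with no cusps. If $v\in K$ is not periodic and has a regular supporting form, then $v$ is a corner.
\end{theorem}

Like the simpleness criterion of \cite{DGK}, the proof starts from the cost of exchanging the ends of two geodesics. Here the exchange is performed only on geodesics that stay together for a long time. Conditions (R2) and (R3) give a lower bound for this cost, and the bound forces the optimal geodesics to have the combinatorics of a lamination (Section~\ref{sec:twist}). Condition (R1) then improves from a quadratic bound to a linear one (Section~\ref{sec:corners}).

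For Theorem~\ref{thm:generic}, we observe that a nonperiodic, nonprincipal corner imposes on $\rho$ one equation from a small family of analytic equations (Section~\ref{sec:generic}). It remains to see that none of these holds identically, which we do by bending and by Kotani theory (Section~\ref{sec:bending}).

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Preliminaries}

Until the end of Section~\ref{sec:corners}, we fix a positive representation $\rho$ with no cusps. The letters $C,c$ denote positive constants that may change from line to line.

\subsection{Reminders: positivity}

Let $\mathsf{M}\exp(\aaa)N^\pm$ be the two standard opposite Borel subgroups, with $\mathsf{M}$ finite. Let $o^\pm$ be the points they fix in the flag variety $\mathcal F$. For $\nn\in N^\pm$, let $\chi_i(\nn)\in\RR$ be the coordinate of $\log\nn$ along the root space of $\pm\alpha_i$.

Let $\omega_i$ be the fundamental weights. Let $\mathsf{v}_i$ be a highest weight vector in the corresponding representation of a finite cover of $G$, and $\mathsf{v}_i^*$ the dual coordinate. For a suitable Euclidean norm, the Iwasawa cocycle $\sigma:G\times\mathcal F\to\aaa$ is given by
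\[
\omega_i(\sigma(g,ho^+))=\log\big(\|gh\mathsf{v}_i\|/\|h\mathsf{v}_i\|\big).
\]

Let $\xi:\partial\Gamma\to\mathcal F$ be the boundary map of $\rho$. Totally positive unipotent elements have positive coordinates $\chi_i$, so positivity of triples \cite{Lus,FG} implies:
\begin{enumerate}
\item[(H)] if $x,y,z\in\partial\Gamma$ are distinct and $h(o^+,o^-)=(\xi(x),\xi(y))$, then $\xi(z)=h\nn^+o^-=h\nn^-o^+$ with $\nn^\pm\in N^\pm$ and $\chi_i(\nn^\pm)\neq0$ for all $i$.
\end{enumerate}
This is a form of Labourie's Property (H) \cite{Lab}. It is the only consequence of positivity used for Theorem~\ref{thm:corners}.

\subsection{Coding geodesics}

We use a finite, strongly connected directed graph, whose edges $e$ are called \emph{letters} and carry labels $g(e)\in\Gamma$. A \emph{word} is a finite path $w=e_1\cdots e_k$; we set $|w|=k$ and $g(w)=g(e_k)\cdots g(e_1)$. A \emph{loop} is a closed word. A bi-infinite path is written $x=(p,q)$, with \emph{past} $p=\cdots e_{-1}e_0$ and \emph{future} $q=e_1e_2\cdots$. We write $q_k=e_1\cdots e_k$, and $x_{\leq t}$ for the past of $x$ at time $t$. The graph can be chosen with the following properties.
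\begin{enumerate}
\item[(C1)] The sequence equal to $g(e_1\cdots e_t)^{-1}$ for $t\geq0$, and to $g(e_{t+1}\cdots e_0)$ for $t<0$, is a quasi-geodesic of $\Gamma$ with uniform constants. We call its limits $p^\infty,q^\infty\in\partial\Gamma$ the \emph{endpoints} of $x$.
\item[(C2)] Every nontrivial element has a positive power conjugate to $g(w)$ for some loop $w$.
\item[(C3)] If two futures start at the same vertex with different letters and have the same endpoint, this endpoint is fixed by a nontrivial element of $\Gamma$. The same holds for pasts.
\end{enumerate}
If $\Gamma$ is free, use reduced words. If $S$ is closed, use a Markov partition of the geodesic flow into rectangles \cite{Rat,AF}. A lifted rectangle is a product of two intervals of $\partial\Gamma$, one tiled by the intervals of its successors and the other by those of its predecessors. An ambiguous endpoint is an endpoint of a tile. Such a point has an eventually periodic code, which gives (C3).

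A \emph{subshift} is a nonempty closed shift-invariant set $Z$ of bi-infinite paths. We write $P(Z)$ for its set of pasts, $\LL(Z)$ for its set of words, and $\LL_k(Z)$ for those of length $k$. The \emph{Rauzy graph} $\Rz_k(Z)$ has vertex set $\LL_k(Z)$; each word of $\LL_{k+1}(Z)$ is an edge from its prefix to its suffix.

\subsection{The potential}

Define an $\aaa$-valued function on pasts by
\[
f(pe)=f_\rho(pe)=\sigma\big(\rho(g(e)),\xi(p^\infty)\big).
\]
The sum of $f$ along a word $w$ following $p$ is $f(p;w):=\sigma(\rho(g(w)),\xi(p^\infty))$. If $w$ is a loop, the sum of $f$ over one period of the periodic path is $\lambda(w):=\lambda(\rho(g(w)))$. Let $\kappa(w)$ be the Cartan projection of $\rho(g(w))$, and let
\[
\delta(w)=\max_i e^{-\alpha_i(\kappa(w))}.
\]

For $x=(p,q)$, choose $h_x$ in a fixed compact subset of $G$, sending $(o^+,o^-)$ to $(\xi(p^\infty),\xi(q^\infty))$. Then
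\begin{equation}\label{eq:frames}
h_{(pw,q)}^{-1}\,\rho(g(w))\,h_{(p,wq)}\in\mathsf{M}\exp(a),\qquad a=f(p;w)+O(1).
\end{equation}
The Anosov property says that $\alpha_i(a)\geq c|w|-C$ for all $i$. Hence $a$ and $f(p;w)$ equal $\kappa(w)+O(1)$, and $\kappa$ is additive up to $O(1)$. So there is $\theta<1$ with
\begin{equation}\label{eq:delta}
\delta(w'ww'')\leq C\,\theta^{|w'|+|w''|}\,\delta(w).
\end{equation}
Words can be joined and closed up by words of bounded length. Therefore $\Lambda_\rho$ is convex, and $\kappa(w)$ lies at bounded distance from it.

We call a bounded function $u$ on pasts \emph{Lipschitz} if $|u(p)-u(p')|\leq C\delta(w)$ whenever $p$ and $p'$ both end with $w$. Conjugation by the element in \eqref{eq:frames} sends a bounded subset of $N^-$ to a set of diameter $O(\delta(w))$, so $f$ is Lipschitz. Let $\tau$ delete the last letter of a past, and put $\partial u=u-u\circ\tau$. The next lemma is a standard form of the Ma\~n\'e lemma; see \cite{Bou,CLT}.

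\begin{lemma}\label{lem:mane}
If $\varphi\in\aaa^*$ is nonnegative on $\Lambda_\rho$, there is a Lipschitz function $u$ with $\varphi\circ f+\partial u\geq0$.
\end{lemma}

\begin{proof}
Let $u(p)=\inf_w\varphi(f(p;w))$, over all words that can follow $p$, including the empty one. This is bounded, because $f(p;w)$ stays near $\Lambda_\rho$. It is Lipschitz by \eqref{eq:delta}, and $u(p)\leq\varphi(f(pe))+u(pe)$.
\end{proof}

\subsection{Exchange costs}

Let $(p,q)$ and $(p',q')$ pass through the same vertex at time $0$. Their \emph{exchange cost} is
\[
\XX(p,p';q,q')=\sum_{k\geq1}\big(f(pq'_k)+f(p'q_k)-f(pq_k)-f(p'q'_k)\big)\in\aaa .
\]
For $(\PSL_2\RR)^d$, this is a negative multiple of the vector of asymptotic slacks of \cite{DGK}. It changes sign when $q$ and $q'$ are swapped. It does not change when $\partial u$ is added to $f$, for $u$ Lipschitz.

We call a subshift \emph{aperiodic} if no endpoint of any of its paths is fixed by a nontrivial element of $\Gamma$.

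\begin{lemma}\label{lem:exchange}
Let $Z$ be aperiodic, and let $(p,q),(p',q')\in Z$. Suppose that $q,q'$ have different first letters, and that $p,p'$ have a longest common suffix $w$. If $w$ is long enough, then for all $i$,
\[
c\,e^{-\alpha_i(\kappa(w))}\leq|\omega_i(\XX(p,p';q,q'))|\leq C\,e^{-\alpha_i(\kappa(w))}.
\]
\end{lemma}

\begin{proof}
Write $p=p_0w$ and $p'=p'_0w$, and define $\nn^\pm\in N^\pm$ by
\[
\xi(q'^\infty)=h_{(p,q)}\nn^+o^-,\qquad \xi(p_0'^\infty)=h_{(p_0,wq)}\nn^-o^+ .
\]
By (C3) and aperiodicity, the two triples of endpoints involved range over a compact set of triples of distinct points. By (H), the $\nn^\pm$ are bounded and the $\chi_i(\nn^\pm)$ are bounded away from $0$.

Let $\nn_a$ be the conjugate of $\nn^-$ by the element in \eqref{eq:frames} for $p_0$ and $w$. Then $\xi(p'^\infty)=h_{(p,q)}\nn_ao^+$. The series for $\omega_i(\XX)$ telescopes to the logarithm of a cross ratio in the $i$-th fundamental representation:
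\[
\omega_i(\XX)=-\log\big|\langle\mathsf{v}_i^*,(\nn^+)^{-1}\nn_a\mathsf{v}_i\rangle\big| .
\]
The weights of this representation are $\omega_i$, then $\omega_i-\alpha_i$ with multiplicity one, then weights obtained by subtracting further simple roots. So the matrix coefficient equals
\[
1+c_i\,\chi_i(\nn^+)\chi_i(\nn^-)e^{-\alpha_i(a)}+O\big(e^{-\alpha_i(a)}\delta(w)\big),
\]
where $c_i$ is a nonzero constant up to sign. Finally $a=\kappa(w)+O(1)$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{A thinness criterion}\label{sec:twist}

In this section we attach to a regular form a subshift of optimal geodesics, and show that it has the following property.

\begin{definition}
A \emph{rectangle of size $M$} consists of four words $awb$, $awb'$, $a'wb$, $a'wb'$, where $|w|\geq M$ and $|a|=|a'|=|b|=|b'|=M$, the last letters of $a,a'$ differ, and the first letters of $b,b'$ differ. A subshift $Z$ is \emph{thin} if it is aperiodic and, for some $M_0$, the set $\LL(Z)$ contains no rectangle of size $M_0$.
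\end{definition}

Thinness does not involve $\rho$, and it passes to smaller subshifts.

\subsection{Regular supporting forms}

\begin{lemma}\label{lem:regular}
For almost every $\varphi\in\aaa^*$, the form $\Omega_\varphi$ vanishes at a single point $v$ of $K$, and either $v$ is principal or $\Omega_\varphi$ is regular. In particular, every nonprincipal corner has a regular supporting form.
\end{lemma}

\begin{proof}
The function $\beta$ is concave and Lipschitz. By Alexandrov's theorem it is twice differentiable at almost every $\varphi$. Its differential there is the unique minimizer $v$, and
\[
\beta(\varphi+\psi)\geq\beta(\varphi)+\psi(v)-C|\psi|^2\qquad\text{for all }\psi\in\aaa^*.
\]
Thus $\Omega_\varphi(x)\geq\psi(v-x)-C|\psi|^2$ for $x\in K$. Optimizing in $\psi$ gives (R1).

Let $\psi=\alpha_i-\alpha_j$ with $i\neq j$. If $\psi(v)=0$, then $\varphi$ maximizes $\beta$ on the line $\varphi+\RR\psi$. The maximizers on this line form an interval. By Fubini's theorem we may assume that $\varphi$ is not one of its endpoints. Then $\beta(\varphi\pm s\psi)=\beta(\varphi)$ for small $s$, which gives (R2).

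For each $J$, the Lipschitz function $\varphi\mapsto\Omega_\varphi(\varpi_J)$ has differential $\varpi_J-\ell(\varpi_J)v$. This differential vanishes almost everywhere on the zero set of the function, and then $v$ is proportional to $\varpi_J$. But $\omega_k(v)>0$ for all $k$, whereas $\omega_k(\varpi_J)=0$ for $k\notin J$. So $J=\{1,\dots,r\}$ and $v$ is principal. This gives (R3).
\end{proof}

\subsection{The minimizing set}\label{subsec:minset}

Fix a regular form $\Omega$ at a point $v$ that is not periodic. Let $\mathcal C$ be the set of nonnegative functions $F=\Omega\circ f+\partial u$ with $u$ Lipschitz. It is nonempty by Lemma~\ref{lem:mane}. Put
\[
Z(F)=\{x\mid F(x_{\leq t})=0\text{ for all }t\in\ZZ\}.
\]
The intersection $Z$ of all the closed sets $Z(F)$ is the intersection of countably many of them. A convex combination of the corresponding functions, with rapidly decreasing positive weights, is an element $F\in\mathcal C$ with $Z(F)=Z$. We fix this $F$.

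\begin{lemma}\label{lem:Z}
\leavevmode
\begin{enumerate}
\item For each $N$ there are $m,c>0$ with the following property. If the last $N$ letters of $x_{\leq0}$ do not form a word of $\LL(Z)$, then $\sum_{|t|\leq m}F(x_{\leq t})\geq c$.
\item The set $Z$ is an aperiodic subshift, and $\kappa(w)/\ell(\kappa(w))\to v$ uniformly as $|w|\to\infty$ in $\LL(Z)$.
\item Every edge of $\Rz_k(Z)$ lies on a directed cycle.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The set of such $x$ is compact and disjoint from $Z$.

(2) If $Z$ were empty, (1) would give $\Omega(\lambda(w))\geq c|w|$ for all loops, contradicting $\Omega(v)=0$. For $w\in\LL(Z)$ we have $\Omega(\kappa(w))=O(1)$, and $\kappa(w)$ is at bounded distance from $\Lambda_\rho$. The convergence follows from (R1). If an endpoint were fixed by $\gamma\neq1$, then $v$ would be proportional to $\lambda(\rho(\gamma^{\pm1}))$, which we excluded.

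(3) Suppose that some edge lies on no directed cycle. Let $u$ be the indicator function of the set of vertices reachable from its head, viewed as a function of the last $k$ letters of a past. Then $\partial u\geq-1$ everywhere, $\partial u\geq0$ on pasts ending with a word of $\LL_{k+1}(Z)$, and $\partial u=1$ on the given edge. By (1) with $N=k+1$, the function
\[
\frac1{2m+1}\Big(\sum_{j=0}^{2m}F\circ\tau^j+c\,(\partial u)\circ\tau^m\Big)
\]
belongs to $\mathcal C$. It does not vanish identically along $Z$, a contradiction.
\end{proof}

\subsection{A twist inequality}

Exchange costs between optimal orbits are always nonnegative. This monotonicity has been used in ergodic optimization by Lopes--Oliveira--Thieullen \cite{LOT} and Bochi--Rams \cite{BR}. The point here is that regularity makes it strict, at the exact scale $\delta(w)$.

\begin{proposition}\label{prop:twist}
For $(p,q),(p',q')\in Z$ and $w$ as in Lemma~\ref{lem:exchange}, with $w$ long enough,
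\[
\Omega(\XX(p,p';q,q'))\geq c\,\delta(w).
\]
Consequently, $Z$ is thin.
\end{proposition}

\begin{proof}
Write $\XX$ for the exchange cost, and let $\psi=\alpha_i-\alpha_j$ with $i,j\in J$. By (R2) and Lemma~\ref{lem:mane}, there are nonnegative functions $F_\pm=(\Omega\pm s\psi)\circ f+\partial u_\pm$. Their average lies in $\mathcal C$, so both vanish along $Z$. Hence
\[
(\Omega\pm s\psi)(\XX)=\sum_k\big(F_\pm(pq'_k)+F_\pm(p'q_k)\big)\geq0 .
\]
Therefore the seminorm $\|\cdot\|_*=|\Omega|+\sum_{i,j\in J}|\alpha_i-\alpha_j|$ satisfies $\|\XX\|_*\leq C\,\Omega(\XX)$. The common kernel of the $\alpha_i-\alpha_j$ in $\aaa_J$ is $\RR\varpi_J$, so by (R3) this seminorm is a norm on $\aaa_J$.

By Lemma~\ref{lem:Z}(2), we have $e^{-\alpha_k(\kappa(w))}=o(\delta(w))$ for $k\notin J$. Since $\XX=\sum_i\omega_i(\XX)\alpha_i^\vee$, Lemma~\ref{lem:exchange} shows that $\XX$ is within $o(\delta(w))$ of a vector of $\aaa_J$ of norm at least $c\delta(w)$. The inequality follows.

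Suppose that $\LL(Z)$ contains a rectangle of large size $M$. Extend its four words to paths of $Z$, with time $0$ at the end of $w$. Let $\XX$ be the exchange cost of the paths through $awb$ and $a'wb'$, and $\XX'$ that of the paths through $awb'$ and $a'wb$. By \eqref{eq:delta}, modifying pasts before their last $|w|+M$ letters, or futures after their first $M$ letters, changes an exchange cost by at most $C\theta^M\delta(w)$. Swapping the futures changes its sign. So
\[
2c\,\delta(w)\leq\Omega(\XX+\XX')\leq C\theta^M\delta(w),
\]
which is false for large $M$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Corners of the limit cone}\label{sec:corners}

In this section we prove Theorems \ref{thm:criterion} and~\ref{thm:corners}.

\subsection{Combinatorics of thin subshifts}

In this subsection $Z$ is any thin subshift, and $\LL=\LL(Z)$. A word or a past is \emph{right-special} if it can be followed in $Z$ by two different letters. \emph{Left-special} words and futures are defined symmetrically. A word that is both is \emph{bispecial}.

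\begin{proposition}\label{prop:special}
\leavevmode
\begin{enumerate}
\item There are finitely many right-special pasts. Every long enough right-special word $w$ is a suffix of exactly one of them, denoted $R_w$.
\item For each $M$, the following holds for all large $N$. Let $w$ be right-special with $|w|\geq N$, and let $|b|=M$. If the last $N$ letters of $w$ followed by $b$ form a word of $\LL$, then $R_wb\in P(Z)$.
\end{enumerate}
The mirror statements hold for left-special words, with a left-special future $Q_w$ beginning with $w$.
\end{proposition}

\begin{proof}
To each right-special past, attach two continuations of length $M_0$ with different first letters. Two distinct pasts with the same attached pair and the same last $M_0$ letters would give a rectangle. This proves finiteness.

Let $M\geq M_0$. Consider right-special words of lengths tending to infinity, all with the same set of continuations of length $M$. Any limit of these words is a right-special past admitting all these continuations. So each long right-special word $w$ shares a long suffix with a right-special past $R_w$ that admits all continuations of $w$ of length $M$. By finiteness, $R_w$ is unique and depends only on a long suffix of $w$. It remains to show that all of $w$ is a suffix of $R_w$.

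Let $w'$ be their longest common suffix. Let $b,b'$ be continuations of $w$ of length $M_0$ with different first letters. We have $|w'|>|w|-M_0$, since otherwise $w$ and $R_w$ give a rectangle. By symmetry, every long left-special word agrees with a left-special future, except for fewer than $M_0$ final letters. If $w'\neq w$, then $w'b$ and $w'b'$ are both left-special. We obtain two distinct left-special futures beginning with $w'$. This is impossible for long $w'$.
\end{proof}

\begin{corollary}\label{cor:dendric}
\leavevmode
\begin{enumerate}
\item The number of special words of length $k$ is bounded, and $\#\LL_k\leq Ck$.
\item For each long $w\in\LL$ there are letters $a_0,b_0$ with $a_0wb_0\in\LL$ and the following property. If $a,b$ are letters with $aw,wb\in\LL$, then $awb\in\LL$ if and only if $a=a_0$ or $b=b_0$.
\item There are $o(k)$ bispecial words of length at most $k$.
\item For large $k$, deleting the first letter gives a bijection from the connected components of $\Rz_{k+1}$ to those of $\Rz_k$.
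\item All words of $\LL_k$ are subwords of a bounded number of words of $\LL$, of length at most $Ck$.
\end{enumerate}
\end{corollary}

\begin{proof}
Statement (1) is immediate, and (2) is trivial unless $w$ is bispecial. In that case let $a_0$ precede $w$ in $R_w$, and let $b_0$ follow $w$ in $Q_w$. The words $a_0wb$ and $awb_0$ lie in $\LL$. If $a\neq a_0$, then $aw$ is not right-special, so $b_0$ is its only continuation.

For (3), suppose that two bispecial words of lengths $k<k'$ have the same pair $(R_w,Q_w)$. Then the longer one has period $k'-k$. Since $Z$ has no periodic path, $k'-k$ tends to infinity with $k$.

For (4), every edge of $\Rz_k$ lifts to $\Rz_{k+1}$, and the vertices $aw$ above $w$ have the common successor $wb_0$.

For (5), cut $\Rz_k$ at its special vertices. Every component contains one, since $Z$ has no periodic path. This leaves a bounded number of arcs, each of which spells a word of $\LL$.
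\end{proof}

By (2), thin subshifts are eventually dendric in the sense of Dolce--Perrin \cite{DP}, as are codings of interval exchanges. Finiteness of branching also underlies the Sturmian-like property of \cite{GSZ}.

\subsection{A transfer function}

We return to $\Omega$, $v$, $F$ and $Z$ from Section~\ref{subsec:minset}. Fix $\psi\in\aaa^*$ with $\psi(v)=0$.

\begin{lemma}\label{lem:transfer}
There is a Lipschitz function $u$ on $P(Z)$ such that $\psi\circ f=\partial u$ on $P(Z)$.
\end{lemma}

\begin{proof}
We first find a H\"older solution. Let $k$ be large. Give each edge of $\Rz_k$ a weight, namely the value of $\psi\circ f$ at some past of $Z$ ending with that word. A closed directed path of length $m$ in $\Rz_k$ spells a loop $w$. Since $F$ vanishes on $P(Z)$, we have $\Omega(\lambda(w))\leq Cm\theta^k$. By (R1),
\[
|\psi(\lambda(w))|^2\leq C\,\ell(\lambda(w))\,\Omega(\lambda(w))\leq Cm^2\theta^k .
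\]
So the total weight of the path is $O(m\theta^{k/2})$.

By Corollary~\ref{cor:dendric}(4), we can choose finitely many pasts whose suffixes give one base vertex in each component of $\Rz_k$, for all large $k$. The components are strongly connected by Lemma~\ref{lem:Z}(3), and they have $O(k)$ vertices. Let $u_k$ assign to each vertex the weight of a shortest directed path from the base vertex. Closing up such paths, we get
\[
|\psi\circ f-\partial u_k|\leq Ck\theta^{k/2}\qquad\text{on }P(Z).
\]
The function $u_{k+1}-u_k$ vanishes at the base vertices, and varies by $O(k\theta^{k/2})$ along each edge of $\Rz_{k+1}$. Hence it is $O(k^2\theta^{k/2})$. The $u_k$ therefore converge to a solution $u$, with $|u(p)-u(p')|\leq C\theta^{k/3}$ whenever $p,p'$ share their last $k$ letters.

We now improve the modulus of continuity. Fix a large $M$, and let $p,p'\in P(Z)$ have a long maximal common suffix $w$. Write $Q_w=wq$. By Proposition~\ref{prop:special}, there are pasts $\tilde p,\tilde p'$, sharing their last $|w|+M$ letters with $p,p'$ respectively, such that $(\tilde p,q)$ and $(\tilde p',q)$ lie in $Z$. By continuity of $u$,
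\[
|u(\tilde p)-u(\tilde p')|=\Big|\sum_k\psi\big(f(\tilde pq_k)-f(\tilde p'q_k)\big)\Big|\leq C\delta(w),
\]
with $C$ independent of $M$. Repeat the construction for the pairs $(p,\tilde p)$ and $(p',\tilde p')$, and so on. After $j$ rounds, \eqref{eq:delta} gives
\[
|u(p)-u(p')|\leq C\delta(w)\sum_{i<j}2^i\theta^{iM}+C\,2^j\theta^{jM/3}.
\]
Take $M$ with $2\theta^{M/3}<1$, and let $j\to\infty$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:criterion}}

It suffices to prove that
\begin{equation}\label{eq:goal}
|\psi(\lambda(w_0))|\leq C\,\Omega(\lambda(w_0))\qquad\text{for every loop }w_0.
\end{equation}
Indeed, let $\psi$ run over a basis of the annihilator of $v$. Then \eqref{eq:goal} shows that the normal cone of $v$ contains a neighborhood of $\Omega$ in this annihilator. The normal cone is also invariant under adding multiples of $\ell$.

For a past $p\notin P(Z)$, let $s(p)$ be its longest suffix in $\LL=\LL(Z)$, possibly empty. Extend $u$ by setting $u(p)=u(\hat p)$, where $\hat p\in P(Z)$ ends with $s(p)$ and depends only on $s(p)$. The extension is Lipschitz. Since $\psi\circ f-\partial u$ vanishes on $P(Z)$, its value at $p$ is $O(\delta(s(p)))$.

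Let $x=(e_t)$ be the periodic path of $w_0$, and put $s_t=s(x_{\leq t})$. These words are finite because $Z$ has no periodic path. Each $s_t$ is a suffix of $s_{t-1}e_t$. We call $t$ a \emph{jump} if it is a proper suffix. Every period contains a jump, and $\delta(s_t)$ decays geometrically between jumps by \eqref{eq:delta}. Summing over one period,
\begin{equation}\label{eq:jumps}
|\psi(\lambda(w_0))|\leq C\sum_{t\text{ jump}}\delta(s_t).
\end{equation}

Fix a large $M$, and then a large $N$ as in Proposition~\ref{prop:special}. Consider a jump with $|s_t|>N$. Write $s_t=we_t$, and let $e$ be the letter preceding $w$ in $x$. Then
\begin{equation}\label{eq:forbidden}
ew\in\LL,\qquad we_t\in\LL,\qquad ewe_t\notin\LL,
\end{equation}
so $w$ is bispecial. Let $a$ and $b$ be the words of length $M$ preceding and following $w$ in $x$. We call the jump \emph{good} if $\LL$ contains both the prefix of $aw$ and the suffix of $wb$ of length $N+M$. All other jumps, including those with $|s_t|\leq N$, are \emph{bad}.

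\emph{Bad jumps.} Each bad jump yields a subword of $x$ of length $N+M$ that is not in $\LL$. This subword either starts $M$ letters before $s_t$, or ends at time $t+M-1$. At different jumps the words $s_t$ start at different positions, so each such subword is used at most twice. By Lemma~\ref{lem:Z}(1), there are at most $C\,\Omega(\lambda(w_0))$ bad jumps per period.

\emph{Good jumps.} Write $R=R_w$ and $Q_w=wq$. By Proposition~\ref{prop:special}, the subshift $Z$ contains a path $(p,q)$ with $p$ ending in $aw$, and a path $(R,q')$ with $q'$ beginning with $b$. Moreover $Rq_M\in P(Z)$. By \eqref{eq:forbidden}, the future $q$ does not begin with $e_t$, and $R$ does not end with $ew$. So Proposition~\ref{prop:twist} applies:
\[
c\,\delta(w)\leq\Omega(\XX(p,R;q,q'))=\sum_{k\geq1}\big(F(pq'_k)+F(Rq_k)\big).
\]
The terms with $k>M$ add up to $O(\theta^M\delta(w))$, by comparison with $F(Rq'_k)=F(pq_k)=0$. For $k\leq M$, we have $F(Rq_k)=0$ and
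\[
F(pq'_k)=F(x_{\leq t+k-1})+O(\theta^{M+k}\delta(w)).
\]
The constants here do not depend on $M$. For large $M$ we conclude that
\[
\delta(s_t)\leq C\delta(w)\leq C'\sum_{k=0}^{M-1}F(x_{\leq t+k}).
\]
So the good jumps contribute at most $C'M\,\Omega(\lambda(w_0))$ to the sum in \eqref{eq:jumps}. This proves \eqref{eq:goal}. \qed

\subsection{Proof of Theorem~\ref{thm:corners} and Corollary~\ref{cor:shape}}

Only countably many points of $K$ are periodic or principal. If such a point is not a corner, its normal cone is convex with empty interior, hence has measure zero. For almost every $\varphi$ minimized at any other point, Lemma~\ref{lem:regular} and Theorem~\ref{thm:criterion} apply. This proves Theorem~\ref{thm:corners}.

The normal cones of distinct corners have disjoint interiors, so corners are countable. Their closed convex hull has the same support function as $K$ on a dense subset of $\aaa^*$, hence equals $K$. By Milman's converse to the Krein--Milman theorem, every extreme point is a limit of corners. The last two statements of the corollary follow directly from Theorem~\ref{thm:corners}. \qed

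%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Generic Hitchin representations}\label{sec:generic}

From now on, $S$ is closed and $G=\PSL_n\RR$ with $n\geq4$.

\subsection{Transverse cocycles}

Let $Y$ be a minimal thin subshift. Following Bonahon's treatment of laminations \cite{Bon}, let $H(Y)$ be the space of real functions $z$ on the nonempty words of $\LL(Y)$ such that
\[
z(w)=\sum_az(aw)=\sum_bz(wb),
\]
the sums being over letters. Invariant measures on $Y$ are examples.

The restriction of $z$ to $\LL_{k+1}$ is a $1$-cycle of $\Rz_k$. For large $k$, Corollary~\ref{cor:dendric}(2) shows that any $1$-cycle extends uniquely to $\LL_{k+2}$. Namely, $z(awb_0)=z(aw)$ for $a\neq a_0$, and $z(a_0wb)=z(wb)$ for $b\neq b_0$, and the remaining value is then forced. So $H(Y)\simeq H_1(\Rz_k;\RR)$, and $H(Y)$ is spanned by its integer-valued elements.

Let $D$ be the number of letters. In the extension step, $\max|z|$ grows by a factor at most $D$, and it does not grow if there is no bispecial word of length $k$. By Corollary~\ref{cor:dendric}(3), we get $|z(w)|\leq e^{o(|w|)}$. Hence $z$ pairs with any H\"older function $h$ on $Y$:
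\[
\langle z,h\rangle=\lim_{k\to\infty}\sum_{w\in\LL_{2k}}z(w)\,h(x_w),
\]
where $x_w\in Y$ has central word $w$. The convergence is exponential, and uniform over functions with a common H\"older bound. The pairing vanishes on H\"older coboundaries. It is an integer when $z$ and $h$ are integer-valued.

The graph $\Rz_k$ is strongly connected with $O(k)$ edges. So the cycle $z$ is a linear combination $\sum_jc_jw_j$ of closed directed paths, with $\sum_j|c_j||w_j|\leq e^{o(k)}$. If $h$ is H\"older on a neighborhood of $Y$, it follows that
\begin{equation}\label{eq:periods}
\langle z,h\rangle=\lim_{k\to\infty}\sum_jc_j\cdot(\text{sum of $h$ over one period of the path $w_j$}).
\end{equation}

We define a linear map
\[
\lambda^Y_\rho:H(Y)\to\aaa,\qquad \lambda_\rho^Y(z)=\langle z,f_\rho\rangle .
\]
By \eqref{eq:periods} it depends only on the conjugacy class of $\rho$. Boundary maps of Anosov representations into $\PSL_n\CC$ vary holomorphically, with locally uniform H\"older bounds \cite[\S6]{BCLS}. So each point of $\Hit_n(S)$ has an analytic chart, with a complex neighborhood $U$, on which the functions $\rho\mapsto f_\rho(p)$ are holomorphic, uniformly bounded, and satisfy
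\begin{equation}\label{eq:holder}
|f_\rho(p)-f_\rho(p')|\leq C\theta^k\qquad\text{if $p,p'$ share their last $k$ letters,}
\end{equation}
for some $\theta<1$. In particular, $\lambda_\rho^Y$ is analytic in $\rho$.

\begin{proposition}\label{prop:nondeg}
For every minimal thin subshift $Y$, there is $\rho\in\Hit_n(S)$ such that $\lambda_\rho^Y$ has rank at least $2$.
\end{proposition}

We postpone the proof to Section~\ref{sec:bending}.

\subsection{Proof of Theorem~\ref{thm:generic}}

Call a pair $(\rho,Y)$ \emph{degenerate} if $Y$ is minimal and thin and $\lambda_\rho^Y$ has rank at most $1$. Suppose that $\Lambda_\rho$ has a corner $v$ that is neither periodic nor principal. By Lemma~\ref{lem:regular} it has a regular form. Let $Y$ be a minimal subshift of the associated set $Z$. By Lemma~\ref{lem:transfer}, the map $\lambda_\rho^Y$ takes values in $\RR v$, so $(\rho,Y)$ is degenerate.

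It therefore suffices to cover the representations of degenerate pairs by countably many closed null sets. There are uncountably many $Y$, so we count them at each scale, in the spirit of Birman--Series \cite{BS}.

Work in a chart where \eqref{eq:holder} holds, and fix $\varepsilon>0$ with $D^{2\varepsilon}\theta^{1/2}<1$. Let $(\rho_0,Y)$ be degenerate. By Proposition~\ref{prop:nondeg} and connectedness of $\Hit_n(S)$, there are integer-valued $z_1,z_2\in H(Y)$ and indices $i_1,i_2$ such that
\[
\Delta_Y(\rho)=\det\big(\omega_{i_a}(\lambda^Y_\rho(z_b))\big)_{1\leq a,b\leq2}
\]
is not identically zero near $\rho_0$. It vanishes at $\rho_0$. So some partial derivative $\partial^A\Delta_Y$, possibly of order zero, vanishes at $\rho_0$ and satisfies $|\partial_j\partial^A\Delta_Y|\geq1/m$ on a closed rational cube $Q\ni\rho_0$, for some integers $j,m$.

Choose $k_0$ such that, for all $k\geq k_0$:
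\begin{itemize}
\item Corollary~\ref{cor:dendric}(2) holds for the words of length $k$;
\item $\#\LL_k(Y)\leq k_0k$;
\item there are at most $\varepsilon k$ bispecial words of length at most $k$.
\end{itemize}
The \emph{type} of the pair consists of $i_1,i_2,A,j,m,Q,k_0$, the set $\LL_{k_0+1}(Y)$, and the restrictions of $z_1,z_2$ to this set. There are countably many types. We fix one.

For $k\geq k_0$, the set $\LL_{k+2}$ is determined by $\LL_{k+1}$ and by the letters $a_0,b_0$ of each bispecial word of length $k$. So there are at most $D^{2\varepsilon k}$ possibilities for $\LL_k(Y)$. Each one determines $z_1,z_2$ on $\LL_k(Y)$, and $|z_b(w)|\leq CD^{\varepsilon|w|}$ uniformly within the type. If $\LL_k(Y)=\LL_k(Y')$, then \eqref{eq:holder} gives $|\Delta_Y-\Delta_{Y'}|\leq C\theta^{k/2}$ on $U$. By Cauchy's estimates, the same bound holds for $\partial^A(\Delta_Y-\Delta_{Y'})$ on $Q$.

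So, for each large $k$, the representations of our type lie in a union of at most $D^{2\varepsilon k}$ closed sets
\[
\{\rho\in Q\mid|\partial^A\Delta_Y(\rho)|\leq C\theta^{k/2}\}.
\]
Each has measure $O(\theta^{k/2})$, since $|\partial_j\partial^A\Delta_Y|\geq1/m$ on $Q$. The intersection over $k$ of these unions is a closed null set, hence nowhere dense. \qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Bending and nondegeneracy}\label{sec:bending}

\subsection{Strategy of the proof of Proposition~\ref{prop:nondeg}}

We assume throughout this section that $Y$ is minimal and thin, and that $\lambda_\rho^Y$ has rank at most $1$ for all $\rho\in\Hit_n(S)$.

We bend a Fuchsian representation along a separating curve. A geodesic crosses such a curve alternately in its two directions. For $n\geq4$, the bending can degenerate so that only a $2\times2$ cocycle survives, sheared alternately by $\zeta$ and by $1/\zeta$. This cocycle behaves like the transfer matrix of a self-adjoint operator with spectral parameter $\zeta$. We show that the spectrum has measure zero, whereas the rank assumption leaves room for only finitely many gap labels.

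\subsection{Crossings}

Identify $\Gamma$ with a cocompact Fuchsian group. Finitely many separating simple closed geodesics fill $S$. So one of them, $\cc$, is crossed by a geodesic $(p^\infty,q^\infty)$ of $Y$. By minimality, all geodesics of $Y$ cross $\cc$ with bounded gaps. Normalize so that $(0,\infty)$ is a lift of $\cc$. Write $\Gamma=\Gamma_1*_{\langle\cc\rangle}\Gamma_2$, with the limit set of $\Gamma_1$ in $[0,\infty]$ and that of $\Gamma_2$ in $[-\infty,0]$.

Map the quasi-geodesic of (C1) to the orbit of a point of $\HH^2$ lying on no lift of $\cc$. The \emph{time} of a lift crossed by $x\in Y$ is the last $t$ at which this sequence is on the side of $p^\infty$. Since $Y$ is aperiodic, the finite set of lifts of time $0$ is locally constant in $x$, on a neighborhood of $Y$.

Let $Y'$ be the set of pairs consisting of $x\in Y$ and a lift of time $0$, crossed from the $\Gamma_1$ side to the $\Gamma_2$ side. Moving to the next such crossing makes $Y'$ a minimal system. A function on $Y'$ gives a function on $Y$ by summing over the lifts of time $0$, so it can be paired with $H(Y)$. We put $I(z)=\langle z,1_{Y'}\rangle$. An invariant probability measure on $Y'$ defines an element $z\in H(Y)$ with $I(z)=1$.

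For each lift, fix an element of $\Gamma$ taking it to $(0,\infty)$. We use this choice for lifts of time $0$, and transport it by the shift. This gives elements $\gamma_j$ for the successive crossings of a geodesic. The transitions $\gamma_{j+1}\gamma_j^{-1}$ are locally constant, and lie alternately in $\Gamma_2\smallsetminus\langle\cc\rangle$ and $\Gamma_1\smallsetminus\langle\cc\rangle$. Call them $g_2$ and $g_1$ for one step of $Y'$. With $W(m)=-1/m$, set
\[
A=g_1W,\qquad B=W^{-1}g_2 .
\]
Both map $[0,\infty]$ into its interior, so they are matrices with positive entries. For a loop $w$ whose periodic path stays near $Y$, the product of the $AB$ over one period is conjugate to $g(w)$.

\subsection{Reduction to a continued fraction}

Let $\iota:\PSL_2\RR\to\PSL_n\RR$ be the irreducible representation, in the monomial basis. The matrices $\iota(A)$ and $\iota(B)$ are totally positive. For $s\in\aaa$, let $\rho_s\in\Hit_n(S)$ equal $\iota$ on $\Gamma_1$ and $e^{-s}\iota\,e^s$ on $\Gamma_2$. Then
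\[
\rho_s(g_1g_2)=\iota(A)\,e^{s^*}\,\iota(B)\,e^s,
\]
where $s\mapsto s^*$ is the opposition involution.

Put $t_j=e^{-\alpha_j(s)}$. On the $i$-th exterior power, $e^s$ acts as $e^{\omega_i(s)}$ times a diagonal matrix whose entries are monomials in $t=(t_1,\dots,t_{n-1})$, the first one being $1$. The same holds for $e^{s^*}$. After removing the scalar factors, we have a cocycle that is polynomial in $t$. It contracts the Hilbert metric of the positive cone, uniformly for $t\in[0,\infty)^{n-1}$. The contraction persists for nearby complex $t$. So the logarithm of the multiplier on the attracting line is holomorphic in $t$, with locally uniform H\"older bounds; see \cite{Rue}. Let $\Phi_i(z;t)$ be its pairing with $z$. By \eqref{eq:periods},
\[
\omega_i(\lambda^Y_{\rho_s}(z))=I(z)\,\omega_i(s+s^*)+\Phi_i(z;t),
\]
and $\Phi_i$ is analytic on a neighborhood of $[0,\infty)^{n-1}$.

Suppose that $I(z)=0$ and $I(z_0)=1$. The rank assumption gives
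\[
\Phi_1(z;t)\big(\omega_2(s+s^*)+\Phi_2(z_0;t)\big)=\Phi_2(z;t)\big(\omega_1(s+s^*)+\Phi_1(z_0;t)\big).
\]
The functions $1,\log t_1,\dots,\log t_{n-1}$ are linearly independent over analytic germs at $t=0$. Since $n\geq4$, the forms $\omega_1+\omega_{n-1}$ and $\omega_2+\omega_{n-2}$ are linearly independent. Hence
\begin{equation}\label{eq:vanish}
\Phi_1(z;\cdot)=\Phi_2(z;\cdot)=0\qquad\text{whenever }I(z)=0 .
\end{equation}

Now take $t=(\zeta,0,\dots,0,1/\zeta)$ with $\zeta>0$. Let $A',B'$ be the upper left $2\times2$ blocks of $\iota(A),\iota(B)$. They have positive entries and positive determinant. The cocycle defining $\Phi_1$ reduces to
\[
T_\zeta=A'\diag(1,1/\zeta)\,B'\diag(1,\zeta).
\]
Moreover $\Phi_2(z;0)=\langle z,\log\det A'B'\rangle$. We rescale $A'$ and $B'$ to have determinant $1$. By \eqref{eq:vanish}, the logarithm of the multiplier of $T_\zeta$ still pairs to zero with $\ker I$.

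Factor each block as a product of a lower unipotent, a diagonal and an upper unipotent matrix. Then $W^{-1}T_\zeta W$ becomes a composition of four M\"obius maps. Along an orbit of $Y'$ we obtain a sequence of maps
\[
m\longmapsto h_j-\frac{b_j}{m},\qquad h_j=d_j\zeta,\ -\frac{d_j}\zeta,\ d_j,\ -d_j\quad\text{for }j\equiv1,2,3,4 \pmod 4,
\]
where $b_j,d_j>0$ are locally constant on $Y'$.

Let $\CC^+$ be the upper half-plane. For $\zeta\in\CC^+$, each group of four maps sends $\CC^+$ into a compact subset of itself. By the Schwarz lemma, the cocycle is uniformly hyperbolic, and the continued fractions
\[
m_j^-=h_j-\frac{b_j}{m^-_{j-1}},\qquad m_j^+=h_j-\frac{b_{j+1}}{m^+_{j+1}}
\]
converge to points of $\CC^+$. They are holomorphic in $\zeta$ and H\"older on $Y'$. The unstable direction is $m_j^-$, and the stable direction is $h_j-m_j^+$. Put
\[
\Theta_\zeta=\sum_{j=1}^4\big(\log m_j^--\tfrac12\log b_j\big),\qquad \arg m_j^-\in(0,\pi).
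\]
Up to sign and a H\"older coboundary, $e^{\Theta_\zeta}$ is the multiplier on the unstable line. The function $\Theta_\zeta$ continues analytically across the half-line $\zeta>0$. There the $m_j^-$ have alternating signs, so $\im\Theta_\zeta=2\pi$. Thus $\langle z,\Theta_\zeta\rangle$ vanishes for $z\in\ker I$ and $\zeta>0$, hence for all $\zeta\in\CC^+$. So there is a holomorphic function $\Psi$ on $\CC^+$ such that
\begin{equation}\label{eq:Psi}
\langle z,\Theta_\zeta\rangle=I(z)\,\Psi(\zeta)\qquad\text{for all }z\in H(Y).
\end{equation}

Let $L(\zeta)\geq0$ be the Lyapunov exponent of $T_\zeta$ for an ergodic probability measure $\nu$ on $Y'$. It is subharmonic on $\CC\smallsetminus\{0\}$ and invariant under complex conjugation. It equals $\re\Psi$ on $\CC^+$. Subharmonic functions that agree almost everywhere are equal, so $L$ does not depend on $\nu$.

Near a real point $E\neq0$, the function $L$ is the sum of a harmonic function and the logarithmic potential of a measure on $\RR$. Hence $L(E+i\eta)\to L(E)$ as $\eta\to0^+$, and $\partial_\eta L(E+i\eta)$ has a finite limit for almost every $E$.

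\subsection{Two lemmas on the Lyapunov exponent}

The first lemma is Kotani's argument \cite{Kot,Sim}. We give the proof because the $h_j$ are not affine in $\zeta$.

\begin{lemma}\label{lem:kotani}
We have $L(E)>0$ for almost every $E\in\RR$.
\end{lemma}

\begin{proof}
Suppose that $\mathcal Z=\{E\in\RR\smallsetminus\{0\}\mid L(E)=0\}$ has positive measure. Let $\EE$ denote summation over $j=1,\dots,4$ followed by integration against $\nu$. Put $a^\pm_j=m_j^\pm-h_j/2\in\CC^+$ and $G_j=1/(a_j^-+a_j^+)$. Taking imaginary parts in the two recursions, and then logarithms, gives
\begin{equation}\label{eq:kot}
2L=\EE\log\frac{\im m^\pm}{\im m^\pm-\im h}\geq\EE\,\frac{\im h}{\im a^\pm}.
\end{equation}
Differentiating the first recursion in $\zeta$ gives
\[
h_j'G_j=(m_j^-)'G_j-(m_{j-1}^-)'G_{j-1}+(m^-_{j-1})'/m^-_{j-1},
\]
so that $\Psi'=\EE(h'G)$.

Let $\zeta=E+i\eta$ with $\eta\to0^+$. For almost every $E\in\mathcal Z$, the quantities $L/\eta$ and $\partial_\eta L=-\im\Psi'$ have the same finite limit. The number $h'_j(E)$ is positive for $j\equiv1,2$, and $h_j$ is a real constant otherwise. We have $\im h=\eta h'(E)(1+o(1))$ and $h'(\zeta)=h'(E)(1+o(1))$. By \eqref{eq:kot}, the averages $\EE(h'(E)/\im a^\pm)$ stay bounded, and hence so does $\EE(h'(E)|G|)$. Therefore
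\begin{multline*}
\EE\Big[h'(E)\Big(\frac1{\im a^-}+\frac1{\im a^+}\Big)\frac{|a^-+\overline{a^+}|^2}{|a^-+a^+|^2}\Big]\\
=\EE\Big[h'(E)\Big(\frac1{\im a^-}+\frac1{\im a^+}+4\im G\Big)\Big]\leq\frac{4L}\eta-4\,\partial_\eta L+o(1)\longrightarrow0 .
\end{multline*}
By Fatou's lemma and Fubini's theorem, the boundary values satisfy
\begin{equation}\label{eq:reflect}
a_1^-=-\overline{a_1^+}\qquad\text{almost everywhere on }\mathcal Z,
\end{equation}
with positive imaginary part, for $\nu$-almost every $y\in Y'$.

We claim that \eqref{eq:reflect} holds for every $y$. For rational $t$, the function $-1/(a_1^--t)-1/(a_1^++t)$ maps $\CC^+$ to itself. For a dense set of $y$, its boundary argument is $\pi/2$ almost everywhere on $\mathcal Z$. The boundary argument depends weak-$*$ continuously on $y$, because its Poisson extension is continuous in $y$. So for every $y$,
\[
\re\frac1{a_1^--t}+\re\frac1{a_1^++t}=0
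\]
almost everywhere on $\mathcal Z$, for all rational $t$. Comparing poles in $t$ proves the claim.

A holomorphic self-map of $\CC^+$ is determined by its boundary values on a set of positive measure. Hence the coefficients $(b_j,d_j)_{j\leq1}$ determine the stable direction, as a function of $\zeta$.

Since $Y$ is infinite, it contains two paths with the same past and different futures. By (C3), their forward endpoints differ. Their geodesics cross the same lifts of $\cc$ up to a last common one, and the next lifts are different. Their coefficients agree in the remote past. Changing some $\gamma_j$ by a power of $\cc$ only conjugates the cocycle by a diagonal matrix, so we may assume that the $\gamma_j$ agree at all common crossings. The two stable directions then agree at the last common crossing, for $\zeta\in\CC^+$, and by continuity for $\zeta>0$.

For $\zeta>0$, after the diagonal factor at this crossing, the stable direction is the kernel of a row vector
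\[
\mathsf r_\zeta\,\diag(1,\zeta^{\pm1})\,C' .
\]
Here $C'$ is the next block $A'$ or $B'$, and $\mathsf r_\zeta$ stays in a compact set of positive row vectors. Letting $\zeta^{\pm1}\to0$, we recover the first row of $C'$ up to scale. If $(\alpha,\beta)$ is the first row of the corresponding matrix $C=A$ or $B$, then the first row of $C'$ is proportional to $(\alpha,(n-1)\beta)$. So we recover $C^{-1}(\infty)$, and with it an endpoint of the next lift. Distinct lifts of $\cc$ share no endpoint, which is a contradiction.
\end{proof}

The second lemma follows the approach of Damanik--Lenz \cite{DL}, with \eqref{eq:Psi} and linear complexity in place of Boshernitzan's condition.

\begin{lemma}\label{lem:uh}
For almost every $E\in\RR$, the cocycle $T_E$ is uniformly hyperbolic.
\end{lemma}

\begin{proof}
Let $T^{(k)}_\zeta(y)$ be the product of $k$ consecutive matrices starting at $y$. The maximal growth rate of a continuous cocycle is the largest Lyapunov exponent of an invariant measure \cite{Sch}. Hence
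\begin{equation}\label{eq:upper}
\max_y\log\|T_\zeta^{(k)}(y)\|\leq kL(\zeta)+o(k)\qquad\text{for every }\zeta\neq0 .
\end{equation}

Take any points $y_k$ and lengths $l_k\to\infty$, and put $u_k(\zeta)=l_k^{-1}\log\|T_\zeta^{(l_k)}(y_k)\|$. These functions are subharmonic and locally uniformly bounded. They converge to $L$ on $\CC^+$, because $\re\Theta_\zeta$ has the same mean for all invariant measures. Consider a half-disc in $\CC^+$ whose diameter avoids $0$, and the harmonic measure $\omega$ of an interior point $\zeta$. Then $u_k(\zeta)\leq\int u_k\,d\omega$ and $L(\zeta)=\int L\,d\omega$. So $\liminf\int(u_k-L)\,d\omega\geq0$, the integral being over the diameter. Together with \eqref{eq:upper}, this gives $u_k\to L$ in $L^1_{\mathrm{loc}}(\RR\smallsetminus\{0\})$.

By Corollary~\ref{cor:dendric}(5), all products of length $2k$ are subproducts of a bounded number of products, of lengths between $2k$ and $Ck$. We apply the previous paragraph to these longer products. Along a subsequence of $k$, their normalized logarithmic norms tend to $L(E)$ for almost every $E$. Fix such an $E$, with $L(E)>0$ by Lemma~\ref{lem:kotani}. Applying \eqref{eq:upper} to the two complementary subproducts, we find, uniformly in $y$,
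\[
\|T_E^{(k)}(y)\|=e^{kL(E)+o(k)},\qquad\|T_E^{(2k)}(y)\|=e^{2kL(E)+o(k)} .
\]
So the most expanded image direction of each block of length $k$ makes an angle at least $e^{-o(k)}$ with the most contracted direction of the next block. For large $k$ in the subsequence, the cones of width $e^{-kL(E)}$ around these image directions are mapped strictly into one another, and their vectors are expanded. This proves uniform hyperbolicity.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:nondeg}}

We conclude with a gap labelling argument, in the spirit of Johnson--Moser \cite{JM}. Choose an integer-valued $z_0\in H(Y)$ with $N:=I(z_0)>0$.

Let $E$ be as in Lemma~\ref{lem:uh}. For complex $\zeta$ near $E$, the unstable line is continuous in $\zeta$, uniformly H\"older in $y$, and real at $\zeta=E$. Choose a real linear form $l_y$, locally constant in $y$, that does not vanish on this line. Let $r_\zeta(y)$ be the multiplier for the normalization $l_y=1$. It has a logarithm that is continuous in $\zeta$ and uniformly H\"older in $y$, with $\im\log r_E\in\{0,\pi\}$.

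For $\zeta\in\CC^+$, the change of normalization $l_y(m_0^-,1)$ stays in a half-plane on each set where $l_y$ is constant. So it has a H\"older logarithm. Hence $\Theta_\zeta-\log r_\zeta$ is the sum of a H\"older coboundary and a locally constant function with values in $i\pi\ZZ$. Pairing with $z_0$ and letting $\zeta\to E$, we get from \eqref{eq:Psi}
\[
N\,\im\Psi(E+i0)\in\pi\ZZ\qquad\text{for almost every }E\in\RR .
\]

The function $e^{-N\Psi}$ is holomorphic on $\CC^+$, and bounded because $L\geq0$. Its boundary values are real almost everywhere, so it is constant. But for $\zeta>0$, the matrix $T_\zeta$ has positive entries, and its lower right entry is at least $c\zeta$. Hence $L(\zeta)\to\infty$ as $\zeta\to+\infty$. This contradiction proves Proposition~\ref{prop:nondeg}, and completes the proof of Theorem~\ref{thm:generic}. \qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
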